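# Convergence of Dziuk's scheme and the BGN scheme with linear elements for mean curvature flow of closed surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The two standard algorithms for moving a triangulated surface by mean curvature are due to Dziuk (1990) and to Barrett, Garcke and Nürnberg (BGN, 2008). We prove that both converge in their original piecewise linear form. The result holds for closed hypersurfaces of any dimension and topology, for arbitrary quasi-uniform initial meshes, and on any compact time interval on which the flow is smooth. The Hausdorff error is $O(\tau+h^2|\log h|)$, the normals converge uniformly, and the meshes stay shape regular. The admissible time steps include $\tau=h^\gamma$ for every $0<\gamma<2$. For Dziuk's scheme with smaller steps, including the semidiscrete scheme, convergence holds as long as the mesh stays regular, and it stays regular for a time independent of $h$ and $\tau$.

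## 1. Introduction

### 1.1 The schemes

Let $d\ge2$. Let $\Gamma(t)\subset\mathbb R^{d+1}$, $0\le t\le T$, be a smooth mean curvature flow of closed, connected, embedded hypersurfaces. The outer normal is $\nu$, the mean curvature is $H=\operatorname{div}\nu$, and the normal velocity is $-H$. Near $\Gamma(t)$, let $\delta(\cdot,t)$ be the signed distance and $\pi(\cdot,t)$ the closest-point projection.

Both schemes move the vertices $x_i^m$ of a simplicial polyhedron $\Gamma_h^m$ that approximates $\Gamma(t_m)$, where $t_m=m\tau$. One finds a continuous piecewise linear $v:\Gamma_h^m\to\mathbb R^{d+1}$ such that

$$\mathfrak m(v,\phi)+\int_{\Gamma_h^m}\nabla(\mathrm{id}+\tau v):\nabla\phi=0\tag{1}$$

for all such fields $\phi$, and sets $x_i^{m+1}=x_i^m+\tau v_i$. Let $\chi_i$ be the hat functions and $n_h$ the face normal.

* **Dziuk's scheme** [9] has $\mathfrak m(v,\phi)=\int_{\Gamma_h^m}v\cdot\phi$.
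* **The BGN scheme** [5] has $\mathfrak m(v,\phi)=\sum_iA_i(\omega_i\cdot v_i)(\omega_i\cdot\phi_i)$, where $A_i=\int_{\Gamma_h^m}\chi_i$ and $\omega_i=A_i^{-1}\int_{\Gamma_h^m}n_h\chi_i$. This is the usual mass-lumped scheme after elimination of the discrete curvature $\kappa_i^{m+1}=\omega_i\cdot v_i$.

### 1.2 Previous results

The survey [6, §4.7.1] records that both schemes appear to converge for surfaces and that no proof is known. The best results I know of are the following.

* **Dziuk's scheme on closed surfaces.** Convergence is known for curved elements of degree $k\ge6$ in the semidiscrete case (B. Li [15]) and of degree $k\ge3$ in the fully discrete case (Bai and Li [3]).
* **The BGN scheme on closed surfaces.** Y. Li [18] proved convergence of an exactly integrated isoparametric version with $k\ge6$ and $\tau\simeq h^2$.
* **Linear elements on curves.** See Dziuk [10] for his scheme, Bai [1] for a stabilized version, and Y. Li [17] and Rao [20] for the BGN scheme.
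* **Other algorithms on surfaces.** Convergence is known for methods that add evolution equations for $\nu$ and $H$ [13, 11, 16], and for methods that prescribe a tangential motion [7, 12].

None of these covers (1) on triangulated closed surfaces.

### 1.3 Results

A polyhedron is *$\Lambda$-shaped* if its faces have diameter at most $\Lambda h$ and inradius at least $h/\Lambda$. It is a *$\Lambda$-mesh* of $\Gamma(t)$ if, in addition, its vertices lie on $\Gamma(t)$ and $\pi$ maps it homeomorphically onto $\Gamma(t)$. We assume that $\Gamma_h^0$ is a $\Lambda_0$-mesh of $\Gamma(0)$, and put

$$\ell=1+|\log h|.$$

The vertices will follow the flow $\Phi_t:\Gamma(0)\to\Gamma(t)$ of a velocity $v_*=-H\nu+w_*$. For Dziuk's scheme, $w_*=0$. For the BGN scheme, $w_*$ is the tangential field for which $\Delta_{\Gamma(t)} v_*$ is normal. This limit velocity was identified by Hu and Li [11]. It exists and is smooth by the Lax–Milgram lemma, elliptic regularity and the inequality

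$$\|w\|_{H^1}\le C(\|\nabla w\|_{L^2}+\|\nu\cdot w\|_{L^2}).\tag{2}$$

Inequality (2) follows from Poincaré's inequality, since $\int\nu\otimes\nu$ is positive definite.

Let $X_h^m$ be the piecewise linear map $\Gamma_h^0\to\Gamma_h^m$, regarded as a map on $\Gamma(0)$ through $\pi$. The main error bounds are

$$\operatorname{dist}_{\rm Hausdorff}(\Gamma_h^m,\Gamma(t_m))\le C(\tau+\ell h^2),\qquad \|n_h-\nu\circ\pi\|_{L^\infty(\Gamma_h^m)}\le C(\tau+h).\tag{3}$$

In both theorems, the positive constants $c,C,T_0$ depend only on the flow and on $\Lambda_0$.

**Theorem 1 (BGN scheme).** Suppose that

$$\varepsilon:=\ell h^2/\tau+\ell^2(\tau+h)\le c.$$

Then the scheme is uniquely solvable up to time $T$. Every $\Gamma_h^m$ is embedded and $C$-shaped, and (3) holds. Moreover,

$$\|X_h^m-\Phi_{t_m}\|_{W^{1,\infty}}\le C\varepsilon,\qquad \max_i\big|\kappa_i^{m+1}+H(\pi(x_i^m,t_m),t_m)\big|\le C(\tau+h)\big(\ell+t_{m+1}^{-1/2}\big).$$

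**Theorem 2 (Dziuk's scheme).** Suppose that $\ell^2(\tau+h)\le c$.

(a) If $h^2\le c\tau$, then the scheme is uniquely solvable up to time $T$. Every $\Gamma_h^m$ is embedded and $C$-shaped, (3) holds, and

$$\|X_h^m-\Phi_{t_m}\|_{L^\infty}\le C(\tau+h),\qquad\|X_h^m-\Phi_{t_m}\|_{W^{1,\infty}}\le C\Big(\sqrt\tau+\frac h{\sqrt\tau+h}\Big).$$

(b) Without any lower bound on $\tau$, the same conclusions hold for $t_m\le T_0$. For any $\Lambda'$, they also hold for $t_m\le T$ as long as $\Gamma_h^0,\dots,\Gamma_h^m$ are $\Lambda'$-shaped, with $c$ and $C$ then depending on $\Lambda'$. Both statements hold for the semidiscrete scheme, with $\tau=0$.

Theorem 1 misses the scaling $\tau\simeq h^2$ by one logarithm. I do not claim that the step size conditions are sharp.

### 1.4 Method

For linear elements, an $O(h)$ error in $H^1$ does not give a small error in $W^{1,\infty}$ by inverse estimates. We therefore follow the strategy of Kunstmann, Li and Lubich [14]: control the $W^{1,\infty}$ norm directly by discrete parabolic regularity, freezing the coefficients at the final time. As in Bai and Li [3], we measure the error by the distance of the vertices from the exact surface.

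The main difficulty is the tangential motion, which could destroy the mesh. If the polyhedron is $\eta$-close to the surface in $W^{1,\infty}$, the rough part of the tangential force is only $O(\eta^2)$ in $W^{-1,\infty}$. The implicit term in (1) damps its effect on the mesh to a distortion rate of about $\eta^2/\tau$. With $\eta\simeq\tau+h$, this rate is small when $h^2\ll\tau\ll1$. Related uses of the implicit term, in energy norms, appear in [1, 17, 18].

For the BGN scheme we also need an almost $O(\tau+h)$ bound on the error in the normal velocity. It comes from a maximal regularity estimate in the maximum norm.

## 2. Preliminaries

Fix a $\Lambda$-mesh of $\Gamma=\Gamma(t)$ with vertices $y_i$, and let $h$ be small. Constants in $\lesssim$ depend only on $\Lambda$ and the flow.

Let $S_h$ be the linear finite element space lifted to $\Gamma$ by $\pi$, and let $I_h$ be nodal interpolation. Write $\|\cdot\|_p$ and $\|\cdot\|_{1,p}$ for the norms of $L^p(\Gamma)$ and $W^{1,p}(\Gamma)$. Put

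$$(u,\psi)=\int_\Gamma u\psi,\qquad a(u,\psi)=\int_\Gamma\nabla u\cdot\nabla\psi,\qquad\langle u,\psi\rangle=\begin{cases}(u,\psi)&\text{(Dziuk)},\\ \int_\Gamma I_h(u\psi)&\text{(BGN)}.\end{cases}$$

The symbol $\mathcal O[\alpha,\beta]$ denotes a linear functional $F$ of the test function with

$$|F(\psi)|\lesssim\alpha\|\psi\|_1+\beta\|\psi\|_{1,1}.$$

We identify finite element functions with their nodal vectors. The norms above are uniformly equivalent on all $\Lambda$-meshes with the same connectivity. For example, $\|\psi\|_{1,\infty}\simeq\max|\psi_i|+h^{-1}\max_{\rm edges}|\psi_i-\psi_j|$. Thus the usual Lipschitz product and chain estimates apply to nodewise operations.

For smooth $f$ and $u,\psi\in S_h$, the standard elementwise estimates (see [8]) give

$$h\|\psi\|_{1,p}\lesssim\|\psi\|_p,\qquad\|f\psi-I_h(f\psi)\|_p+h\|f\psi-I_h(f\psi)\|_{1,p}\lesssim h^2\|\psi\|_{1,p},\tag{4}$$

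$$|\langle u,\psi\rangle-(u,\psi)|\lesssim h^2\|u\|_{1,\infty}\|\psi\|_{1,1},\qquad|a(I_hf,\psi)|\lesssim\|\psi\|_1.\tag{5}$$

The last bound uses $a(f,\psi)=-(\Delta f,\psi)$ and (4).

**Normal and tangential fields.** Put

$$\psi^\nu=I_h(\psi\nu),\qquad T_h=\{\phi\in S_h^{d+1}:\phi_i\cdot\nu(y_i)=0\text{ for all }i\}.$$

Every element of $S_h^{d+1}$ splits uniquely as $\psi^\nu+\phi$ with $\phi\in T_h$. The splitting is bounded in $L^p$ and $W^{1,p}$. By (4),

$$\|\nu\cdot\phi\|_p+h\|\nu\cdot\phi\|_{1,p}\lesssim h^2\|\phi\|_{1,p}\qquad(\phi\in T_h).\tag{6}$$

For Lipschitz $\psi$ and $\phi$, the product rule gives

$$a(\psi\nu,\phi)=a(\psi,\nu\cdot\phi)+\sum_{k=1}^{d+1}\int_\Gamma\nabla\nu_k\cdot(\psi\nabla\phi_k-\phi_k\nabla\psi).\tag{7}$$

In the last integral, integration by parts moves all derivatives onto either $\psi$ or $\phi$. Together with (4) and (6), this gives, for $\psi\in S_h$, $\phi\in T_h$ and $\{p,p'\}=\{1,\infty\}$,

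$$|a(\psi^\nu,\phi)|\lesssim\min\big(\|\psi\|_p\|\phi\|_{1,p'},\ \|\psi\|_{1,p}\|\phi\|_{p'}\big).\tag{8}$$

**Lemma 3.** Let $q_i=\Phi_t^{-1}(y_i)$. If points $q_i'\in\Gamma(0)$ satisfy $\|q'-q\|_{1,\infty}\le c(\Lambda)$, then for any $t'\in[0,T]$ the points $y_i'=\Phi_{t'}(q_i')$ form a $C(\Lambda)$-mesh of $\Gamma(t')$.

*Proof.* Regard $y'$ as a finite element map on $\Gamma(t)$. Both $y'$ and $\pi(y',t')$ differ from the diffeomorphism $\Phi_{t'}\circ\Phi_t^{-1}$ by $O(c+h)$ in $W^{1,\infty}$. Hence both are uniformly bi-Lipschitz. The second is onto $\Gamma(t')$ by invariance of domain. ∎

**Kernel bounds.** We use the following classical consequences of the resolvent and heat parametrices on a closed manifold (see [21] for the calculus with a parameter). They hold uniformly in $t$.

Let $\varrho=\operatorname{dist}(y,y')$ and $|\arg\lambda|\le3\pi/4$, and let $s=|\lambda|^{-1/2}$ be bounded. Then $(\lambda-\Delta)^{-1}:L^2\to H^2$ is uniformly bounded, and its kernel $G(y,y')$ satisfies

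$$|G|\lesssim \frac{s\varrho^{1-d}}{(1+\varrho/s)^{4}},\qquad|\nabla_y^j\nabla_{y'}^kG|\lesssim\frac{\varrho^{2-d-j-k}}{(1+\varrho/s)^{4}}\quad(1\le j+k\le3).\tag{9}$$

For bounded times $s>0$, the heat kernel satisfies

$$|\nabla_y^kp_s(y,y')|\lesssim s^{-(d+k)/2}e^{-c\varrho^2/s}\qquad(0\le k\le4).\tag{10}$$

## 3. Maximum-norm estimates

Estimates of the following kind go back to [19, 4]; for surfaces see [8, 2]. We prove the form that we need.

**Proposition 4.** Let $|\zeta|\le2T+2$ and $|\arg\zeta|\le3\pi/4$, with $\zeta=0$ allowed. Put $\sigma=|\zeta|^{1/2}+h$ and $\ell_\sigma=1+\log(\sigma/h)$. Suppose that $u\in S_h$ satisfies

$$\langle u,\psi\rangle+\zeta a(u,\psi)=a(U,\psi)+F(\psi)\qquad(\psi\in S_h),$$

where $F=\mathcal O[\alpha,\beta]$ and $\|\nabla U\|_\infty\le\gamma$. Then

$$\|u\|_\infty\lesssim\alpha+\frac{\beta+\gamma}\sigma,\qquad\sigma\|u\|_{1,\infty}\lesssim\alpha+\frac{\ell_\sigma\beta+\gamma}\sigma.$$

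*Proof.* Functions may be complex valued, and the forms are extended bilinearly. Put $s=|\zeta|^{1/2}$.

**Case 1: $s\le L'h$, for any fixed $L'$.** The matrix of $h^{-d}(\langle\cdot,\cdot\rangle+\zeta a)$ has bounded entries and couples only neighbouring vertices. Its inverse is bounded in the Euclidean operator norm, by the sector condition.

Conjugation by $\operatorname{diag}_i(e^{c|y_i-y_k|/h})$ changes this matrix by $O(c)$. For small $c$, the entries of the inverse are therefore $O(e^{-c|y_i-y_k|/h})$, so the inverse is bounded in the maximum norm. By (4), the right-hand side is $\mathcal O[\alpha+(\beta+\gamma)/h,0]$. This gives the first bound, and (4) gives the second.

**Case 2: $s\ge L^2h$ with $L$ large, and $\langle\cdot,\cdot\rangle=(\cdot,\cdot)$.** Divide by $\zeta$ and rename the data. With $\lambda=1/\zeta$, the equation becomes

$$\lambda(u,\psi)+a(u,\psi)=a(U,\psi)+F(\psi),$$

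and we must show

$$\|u\|_\infty/s\lesssim s\alpha+\beta+\gamma,\qquad\|\nabla u\|_\infty\lesssim s\alpha+\ell_\sigma\beta+\gamma.\tag{11}$$

Put $R=Lh$ and $\ell'=\log(2+s/R)$, and define

$$[f]=\sup_xR^{-d/2}\|f\|_{L^2(B(x,R))},\qquad Z=[u]/s+[\nabla u],$$

$$D=\sup_x\inf_{c\in\mathbb C}R^{-1-d/2}\|u-c\|_{L^2(B(x,3R))}.$$

Until $L$ is fixed, constants are independent of $L$.

*A Caccioppoli estimate.* Take a cutoff $0\le\chi\le1$ that equals $1$ on $B(x,R)$, vanishes outside $B(x,2R)$, and has $|\nabla\chi|\le1/R$. Test with $\psi=I_h(\chi\,\overline{(u-c)})$. On each simplex $S$,

$$\nabla\psi=(\max_S\chi)\nabla\bar u+O(R^{-1}\|u-c\|_{L^\infty(S)}).$$

Summing over the simplices and taking the supremum over $x$ gives

$$[\nabla u]^2\lesssim[\nabla u]D+R(s^{-2}[u]+\alpha)D+(\beta+\gamma)([\nabla u]+D).$$

Since $R/s\le1/L$, it follows that

$$[\nabla u]\lesssim D+Z/L+s\alpha+\beta+\gamma.\tag{12}$$

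*Duality.* Let $f$ be supported in $B(x,3R)$ with $\|f\|_2\le R^{-d/2}$, and put $\varphi=(\lambda-\Delta)^{-1}f$. Cover $\Gamma$ by balls $B_k$ of radius $R$ with bounded overlap, and set

$$\mathcal N=\sum_kR^{d/2}\|\varphi\|_{H^2(2B_k)}.$$

We estimate $\mathcal N$ by the $H^2$ bound for balls within distance $10R$ of $x$, and by (9) for the others. The $L^1$ norms are estimated by (9). This gives

$$\|\varphi\|_1\lesssim s^2,\qquad\|\varphi\|_{1,1}\lesssim s,\qquad\mathcal N\lesssim\ell'.\tag{13}$$

If $\int f=0$, we may subtract $G(y,x)$ from the kernel. Then $|\nabla^j\varphi|\lesssim R\varrho^{1-d-j}(1+\varrho/s)^{-4}$ for $j\le2$ and $\varrho=\operatorname{dist}(\cdot,x)\ge6R$. In this case

$$\|\varphi\|_1\lesssim Rs,\qquad\|\varphi\|_{1,1}\lesssim R\ell',\qquad\|\varrho\varphi\|_1\lesssim Rs^2,\qquad\mathcal N\lesssim1.\tag{14}$$

Let $\Pi$ be a local quasi-interpolant into $S_h$ that is bounded in $L^1$ and $W^{1,1}$ and has the usual $H^2$ approximation property. For example, mollify at scale $h$ in charts with an even kernel and apply $I_h$. The equation gives

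$$(u,f)=\lambda(u,\varphi-\Pi\varphi)+a(u-U,\varphi-\Pi\varphi)+a(U,\varphi)+F(\Pi\varphi).$$

The first two terms are $O(h(Z+\gamma)\mathcal N)$. Taking the supremum over $f$ and $x$, and using (13), we get

$$[u]/s\lesssim(\ell'h/s)Z+s\alpha+\beta+\gamma,\qquad\text{where }\ell'h/s\lesssim1/L.\tag{15}$$

If $\int f=0$, then $a(U,\varphi)=(U-U(x),f-\lambda\varphi)=O(R\gamma)$ by (14). Hence

$$D\lesssim Z/L+s\alpha+\ell'\beta+\gamma.\tag{16}$$

Combine (12), (15) and (16), and fix $L$ large. This gives $Z\lesssim s\alpha+\ell'\beta+\gamma$. Insert this bound in (15) and use $(\ell')^2h\lesssim s$. For finite element functions and their gradients, $[\cdot]$ is now equivalent to $\|\cdot\|_\infty$. This proves (11).

**Case 3: the lumped product, with $s\ge L'h$.** By (4) and (5), Case 2 applies with $\alpha$ replaced by $\alpha+h\|u\|_{1,\infty}$. For large $L'$, the extra term is absorbed in the second bound. The first bound then follows from $h\ell_\sigma\le\sigma$. ∎

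**Corollary 5.** If $w\in T_h$ and $a(w,\phi)=\mathcal O[\alpha,\beta]$ for $\phi\in T_h$, then $\|w\|_{1,\infty}\lesssim\alpha+\ell\beta$.

*Proof.* Testing with $w$ and using (2) and (6) gives $\|w\|_2\lesssim\alpha+\beta$. By (8), $a(w,\phi)=\mathcal O[\alpha+\|w\|_{1,\infty},\beta]$ for all $\phi\in S_h^{d+1}$.

Multiply by $s^2$, where $h\le s\le1$, and add $\langle w,\phi\rangle$ to both sides. Proposition 4, applied to each component, gives

$$\|w\|_{1,\infty}\lesssim s^{-1}\|w\|_\infty+s\|w\|_{1,\infty}+\alpha+\ell\beta.$$

Fix $s$ small. Then use $\|w\|_\infty\le c\|w\|_{1,\infty}+C_c\|w\|_2$ with $c$ small. ∎

Define $\mathcal A$ on $S_h$ by $\langle\mathcal Au,\psi\rangle=a(u,\psi)$, and put

$$E=(1+\tau\mathcal A)^{-1},\qquad\|u\|_{-1}=\sup_{\psi\in S_h}|\langle u,\psi\rangle|/\|\psi\|_{1,1}.$$

Proposition 4 with $\zeta=0$ shows that $\|u\|_\infty\simeq\sup_\psi|\langle u,\psi\rangle|/\|\psi\|_1$.

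**Corollary 6.** For $k\ge1$, $t_k\le T$ and $i=0,1,2$, the operator $P=E^k(1-E)^i$ satisfies

$$\|Pu\|_\infty+t_k^{1/2}\|Pu\|_{1,\infty}\lesssim k^{-i}\|u\|_\infty,\qquad\|Pu\|_\infty\lesssim k^{-i}t_k^{-1/2}\|u\|_{-1}.$$

Moreover, $\|E^ku\|_{1,\infty}\lesssim\|u\|_{1,\infty}$, and

$$\|Eu\|_{1,\infty}\lesssim\ell\tau^{-1}\|u\|_{-1},\qquad\|E^ku\|_{1,\infty}\lesssim(t_k+h^2)^{-1}\|u\|_{-1}\quad(k\ge2).$$

*Proof.* The operator $P$ is the Cauchy integral of $(1-\tau\lambda)^{-k-i}(-\tau\lambda)^i(\lambda+\mathcal A)^{-1}$ over the boundary of $\{|\lambda|\ge1/(2t_k),\ |\arg\lambda|\le3\pi/4\}$. By Proposition 4, the resolvent has norm

* $O(|\lambda|^{-1})$ on $L^\infty$;
* $O(|\lambda|^{-1/2})$ from $L^\infty$ to $W^{1,\infty}$, and from $\|\cdot\|_{-1}$ to $L^\infty$;
* $O(|\lambda|^{-1})$ on $W^{1,\infty}$, by taking $U=u$ and using $\lambda(\lambda+\mathcal A)^{-1}u=u-(\lambda+\mathcal A)^{-1}\mathcal Au$.

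We have $|1-\tau\lambda|\ge1+\tau|\lambda|/\sqrt2$ on the rays and $|1-\tau\lambda|\ge1-1/(2k)$ on the arc. Integration gives all but the last two bounds.

The bound for $E$ is Proposition 4. For $k\ge2$, splitting $E^k$ into two nearly equal powers gives the factor $t_k^{-1}$. Two inverse estimates give the factor $h^{-2}$. ∎

## 4. One time step

Fix $t=t_m$ with $t+\tau\le T$ and drop the index $m$. Write

$$x_i=y_i+\rho_i\nu(y_i),\qquad y_i=\pi(x_i,t),\qquad\rho_i=\delta(x_i,t),$$

and assume that the $y_i$ form a $\Lambda$-mesh. Put

$$\eta=\tau+h+\|\rho\|_{1,\infty},\qquad\bar\rho=\|\rho\|_\infty+\eta^2,\qquad\sigma=\sqrt\tau+h.$$

Throughout this section we assume, with $c=c(\Lambda)$ small, that

$$\ell^2\tau\le1,\qquad\ell\eta\le c,\qquad\text{and, for BGN, }\ \ell\eta^2/\tau\le c.\tag{17}$$

### 4.1 Linearization

Define $b$ on $\Gamma$ by $I_h\mathrm{id}=\mathrm{id}+b\nu$. Then $\|b\|_\infty+h\|b\|_{1,\infty}\lesssim h^2$. Put $r=\rho+b$. The map $X=I_h\mathrm{id}+\rho^\nu$ parametrizes $\Gamma_h$ over $\Gamma$, and by (4),

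$$\|X-\mathrm{id}-r\nu\|_{1,\infty}\lesssim\eta^2,\qquad\|r\|_{1,\infty}\lesssim\eta.\tag{18}$$

In particular, $\Gamma_h$ is embedded. We pull everything back to $\Gamma$ by $X$. Let $J$ be the area element, let $N=Jn_h$, and let $a_X$ be the Dirichlet form of $\Gamma_h$. Taylor expansion in $\nabla X$ gives

$$J=1+O(\bar\rho),\qquad N=\nu-\nabla r+O(\bar\rho),\qquad(a_X-a)(v,\phi)=\mathcal O[0,\eta\|v\|_{1,\infty}].\tag{19}$$

Each $\omega_i$ is an average of unit vectors within $O(\eta)$ of $\nu(y_i)$. Therefore

$$\omega_i=\nu(y_i)+O(\eta),\qquad\omega_i\cdot\nu(y_i)=1+O(\eta^2).\tag{20}$$

System (1) is uniquely solvable. This is clear for Dziuk's scheme. For BGN, a solution of the homogeneous system is a constant vector orthogonal to every $\omega_i$. It vanishes by (20), because the Gauss map is onto.

**Lemma 7.** For Lipschitz vector fields $\phi$,

$$a_X(X,\phi)=(HN,\phi)+a(r,\nu\cdot\phi)-(|\nabla\nu|^2r,\nu\cdot\phi)+\mathcal O[0,\eta^2].$$

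*Proof.* For a general map $X=\mathrm{id}+\xi$, put $\mathcal R(\xi)=a_X(X,\phi)-(HN,\phi)$, where $H$ remains the mean curvature of $\Gamma$. The integrand is smooth in $\nabla\xi$ and linear in $(\phi,\nabla\phi)$, and $\mathcal R(0)=0$. By (18) and Taylor's formula,

$$\mathcal R(\xi)=\mathcal R'(0)[r\nu]+\mathcal O[0,\eta^2].$$

For smooth $\xi$, the first variation formula gives $\mathcal R(\xi)=((H_\xi-H)N,\phi)$, where $H_\xi$ is the mean curvature of the perturbed surface. The derivative of $H_\xi$ in a smooth direction $r\nu$ is $-\Delta r-|\nabla\nu|^2r$. Thus

$$\mathcal R'(0)[r\nu]=a(r,\nu\cdot\phi)-(|\nabla\nu|^2r,\nu\cdot\phi).$$

Both sides are continuous in $r\in H^1$, so the identity extends to Lipschitz $r$. ∎

Split the velocity error as

$$v-I_hv_*=g^\nu+w,\qquad g\in S_h,\quad w\in T_h.$$

Thus $v=u^\nu+v^T$, with $u=g-I_hH$ and $v^T=w+I_hw_*\in T_h$. Put

$$\mu=1+\|g\|_\infty+\|w\|_{1,\infty},\qquad\beta=\eta^2+\eta\tau\|v\|_{1,\infty}.$$

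By Lemma 7 and (19), scheme (1) reads

$$\mathfrak m(v,\phi)+(HN,\phi)+\tau a(v,\phi)+a(r,\nu\cdot\phi)-(|\nabla\nu|^2r,\nu\cdot\phi)=\mathcal O[0,\beta].\tag{21}$$

By (6), its tangential part is

$$\mathfrak m(v,\phi)+(HN,\phi)+\tau a(v,\phi)=\mathcal O[0,\beta]\qquad(\phi\in T_h).\tag{22}$$

**Lemma 8 (normal part).** For $\psi\in S_h$, both of the following hold:

$$\langle g,\psi\rangle+a(r+\tau g,\psi)=\mathcal O[\eta\mu,\beta],\tag{23}$$

$$\langle g,\psi\rangle+a(r+\tau g,\psi)=\mathcal O[0,(\tau+\bar\rho)\mu+\beta].\tag{24}$$

*Proof.* Take $\phi=\psi^\nu$ in (21). We use (4), (5), (8), (19) and the identity $a(u\nu,\psi\nu)=a(u,\psi)+(|\nabla\nu|^2u,\psi)$. They give

$$\begin{aligned}\tau a(v,\phi)&=\tau a(g,\psi)+\mathcal O[\tau\mu,\beta],\\ a(r,\nu\cdot\phi)-(|\nabla\nu|^2r,\nu\cdot\phi)&=a(r,\psi)+\mathcal O[\bar\rho,\eta^2],\\ (HN,\phi)&=\langle I_hH,\psi\rangle+\mathcal O[\bar\rho,h^2].\end{aligned}$$

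For neighbouring vertices, $\nu(y_i)\cdot\nu(y_j)=1+O(h^2)$. With (19) and (20), this gives

$$\mathfrak m(v,\phi)=\langle u,\psi\rangle+\mathfrak c(\psi)+\mathcal O[\bar\rho\mu,0].$$

Here $\mathfrak c(\psi)=(v^T,\psi^\nu)$ for Dziuk's scheme, and $\mathfrak c(\psi)=(N,I_h(\psi v^T))$ for BGN. Since $u+I_hH=g$, it remains to show that $\mathfrak c$ is both $\mathcal O[\eta\mu,0]$ and $\mathcal O[0,\bar\rho\mu]$.

For Dziuk's scheme, (4) and (6) give $\mathfrak c=\mathcal O[0,h^2\mu]$, which implies both bounds. For BGN, insert $N=\nu-\nabla r+O(\bar\rho)$ and apply (6) to $I_h(\psi v^T)\in T_h$. Estimating the term with $\nabla r$ directly gives the first bound. Integrating it by parts gives the second. ∎

### 4.2 Bounds on the velocity

**Lemma 9 (Dziuk).** We have $\tau\|v\|_{1,\infty}\lesssim\eta$, and

$$\|g\|_\infty+\|w\|_{1,\infty}\lesssim\frac\eta\sigma+\ell_\sigma\frac{\eta^2}{\sigma^2},\qquad\|w\|_\infty\lesssim\eta\Big(1+\frac\eta\sigma\Big).$$

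*Proof.* Let $V=v-I_hv_*$ and $Y=\|V\|_\infty+\sigma\|V\|_{1,\infty}$. Then $\beta\lesssim\eta^2+\eta\sigma Y$. By (21), (19), (5) and (7),

$$(V,\phi)+\tau a(V,\phi)=-a(r\nu,\phi)+\mathcal O[\eta(1+Y),\beta].$$

Proposition 4 gives $Y\lesssim\eta/\sigma+\ell\eta Y$. By (17), $Y\lesssim\eta/\sigma$. Hence $\|g\|_\infty\lesssim\eta/\sigma$, $\tau\|v\|_{1,\infty}\lesssim\eta$ and $\beta\lesssim\eta^2$.

Now let $\phi\in T_h$. The terms $(HN,\phi)$ and $\tau a(u^\nu,\phi)$ are $\mathcal O[\eta,0]$, by (19), (6) and (8). Also $\mathfrak m(v,\phi)=(w,\phi)+\mathcal O[\eta\|v\|_\infty,0]$. Thus (22) gives

$$(w,\phi)+\tau a(w,\phi)=\mathcal O[\eta(1+\eta/\sigma),\eta^2].$$

The same bound holds for $\phi=\psi^\nu$, because the left-hand side is then $\mathcal O[h\|w\|_\infty+\tau\|w\|_{1,\infty},0]$ by (4), (6) and (8). So it holds for all $\phi\in S_h^{d+1}$, and Proposition 4 gives the bounds on $w$. ∎

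**Lemma 10 (BGN).** We have $\tau\|v\|_{1,\infty}\lesssim\eta$, and

$$\|w\|_{1,\infty}\lesssim\Big(\frac\eta\tau+\ell\Big)\|g\|_\infty+\frac{\ell\eta^2}\tau,\qquad\eta\mu\lesssim\eta+\frac{\ell\eta^2}\tau\|g\|_\infty.\tag{25}$$

*Proof.* By (17), $\eta\le\sqrt\tau\simeq\sigma$. Let $Y=\|g\|_\infty+\sigma\|g\|_{1,\infty}$. Then $\beta\lesssim\eta^2+\eta\sigma Y+\eta\tau\mu$. Proposition 4 applied to (23) gives $Y\lesssim\eta\mu+(\eta+\ell\beta)/\sigma$. By (17), it follows that

$$Y\lesssim\eta/\sigma+\eta\mu,\qquad\beta\lesssim\eta^2\mu.\tag{26}$$

Let $\phi\in T_h$. By (4), $(HN,\phi)=(N,I_h(H\phi))+\mathcal O[0,h^2]$. The first two terms of (22) therefore combine into a product of two small factors:

$$\mathfrak m(v,\phi)+(HN,\phi)=\sum_iA_i\big(\omega_i\cdot v_i+H(y_i)\big)(\omega_i\cdot\phi_i)+\mathcal O[0,h^2].$$

By (20),

$$|\omega_i\cdot v_i+H(y_i)|\lesssim\|g\|_\infty+\eta\mu,\qquad|\omega_i\cdot\phi_i|\lesssim\eta|\phi_i|.\tag{27}$$

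Since $\Delta v_*$ is normal, (4) and (6) give $a(I_hv_*,\phi)=\mathcal O[0,h]$. By (8), $a(g^\nu,\phi)=\mathcal O[0,\|g\|_\infty]$. Divide (22) by $\tau$ and use $h\le\eta\le\eta^2/\tau$. We obtain

$$a(w,\phi)=\mathcal O\Big[\frac\eta\tau\|g\|_\infty,\ \|g\|_\infty+\frac{\eta^2}\tau\mu\Big]\qquad(\phi\in T_h).$$

Apply Corollary 5 and absorb the term $(\ell\eta^2/\tau)\|w\|_{1,\infty}$. This gives the first bound in (25), and the second follows from it.

Inserting the second bound in (26) gives $Y\lesssim\eta/\sigma$. Finally,

$$\tau\|v\|_{1,\infty}\lesssim\tau+\sigma Y+(\eta+\ell\tau)Y\lesssim\eta.\qquad∎$$

For both schemes we now have

$$\tau\mu+\tau\|g\|_{1,\infty}\lesssim\eta,\qquad\beta\lesssim\eta^2.\tag{28}$$

### 4.3 The new mesh

A superscript $+$ refers to time $t+\tau$. Put $q_i=\Phi_t^{-1}(y_i)$.

**Lemma 11.** The points $y_i^+$ form a $C(\Lambda)$-mesh of $\Gamma(t+\tau)$, and

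$$\rho^+=\rho+\tau(g+f),\qquad\|f\|_{1,\infty}\lesssim\tau\mu^2,\tag{29}$$

$$\|q^+-q\|_\infty\lesssim\tau(\|w\|_\infty+\eta),\qquad\|q^+-q\|_{1,\infty}\lesssim\tau(\|w\|_{1,\infty}+\eta).\tag{30}$$

For fixed nodal vectors $z$ and $\psi$,

$$\begin{aligned}\langle z,\psi\rangle^+-\langle z,\psi\rangle&=\mathcal O[\tau\mu\|z\|_\infty,0],\\ a^+(z,\psi)-a(z,\psi)&=\mathcal O[0,\tau\mu\|z\|_{1,\infty}],\\ a^+(b^+,\psi)-a(b,\psi)&=\mathcal O[0,\tau\mu h].\end{aligned}\tag{31}$$

*Proof.* At each vertex, $x^+=y+p\nu+\tau v^T$, where $p=\rho+\tau u$ satisfies $\|p\|_{1,\infty}\lesssim\eta$. At the point $y+p\nu(y)$ we have $\delta=p$, $\nabla\delta=\nu(y)$ and $\partial_t\delta=H(y)$. Hence $\delta(x^+,t+\tau)-p-\tau H(y)$ is a quadratic form in $(\tau v^T,\tau)$ with smooth coefficients. This proves (29).

Let $\Psi(x,t)=\Phi_t^{-1}(\pi(x,t))$ and

$$\Theta(y,p,\xi,\tau)=\Psi\big(y+p\nu(y)+\tau w_*(y)+\xi,\ t+\tau\big)-\Psi(y,t).$$

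Then $q^+-q=\Theta(y,p,\tau w,\tau)$ and $\Theta(y,p,0,0)=0$. On $\Gamma$ we have $D\Psi\,\nu=0$ and $\partial_t\Psi+D\Psi\,v_*=0$, so $\partial_\tau\Theta(y,0,0,0)=0$. Therefore $\Theta=\Theta_1\xi+\tau p\,\Theta_2+\tau^2\Theta_3$ with smooth $\Theta_k$. This proves (30).

By Lemma 3 and (28), $y^+$ is a $C(\Lambda)$-mesh. Also $\|y^+-y\|_{1,\infty}\lesssim\tau\mu$.

Consider a simplex with vertices $y_0,\dots,y_d$ and barycentric coordinates $\chi_k$. The lift is $\pi(\sum\chi_ky_k,t)$, and

$$b=\delta\Big(\sum\chi_ky_k,t\Big)-\sum\chi_k\delta(y_k,t).$$

By Taylor's formula, $h^{-2}b$ and $h^{-2}$ times the metric tensor are smooth functions of $\chi$, $y_0$, $(y_k-y_0)/h$ and $t$, uniformly in $h$. The last three arguments change by $O(\tau\mu)$. This proves (31). ∎

## 5. Many time steps

We restore the time index. Note that $\rho^0=0$ and $\eta_0=\tau+h$. Given constants $\Lambda,K,M\ge1$, put

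$$M_j=M+\ell^{-1}t_{j+1}^{-1/2}.$$

The second term allows for an initial layer in the BGN velocity. The induction hypothesis is:

> **H($n$).** For $j\le n$, the points $y_i^j$ form a $\Lambda$-mesh and $\eta_j\le K\eta_0$. For $j<n$, $\mu_j\le M_j$.

We assume that $\ell^2\eta_0$, and for BGN also $\varepsilon$, is sufficiently small in terms of $\Lambda,K,M$. Then $\ell^{-1}$ is small as well, and H($n$) implies (17) for all steps $j\le n$. Constants in $\lesssim$ do not depend on $K$ or $M$ unless stated.

**Lemma 12.** Assume H($n$) and $t_{n+1}\le T$.

(a) Suppose also that $\mu_n\le M_n$. For $0\le i\le n$ and $k=n+1-i$,

$$\eta_{n+1}\le C_1\Big(\eta_0+t_k^{-1/2}\|\rho^i\|_\infty+Mt_k^{1/2}\eta_i+M\sum_{j=i}^n\tau t_{n+1-j}^{-1/2}\eta_j\Big),\tag{32}$$

where $C_1\ge1$ is independent of $K$ and $M$.

(b) If $h^2\le\tau$, then

$$\|g^n\|_\infty\le C_{K,M}\,\eta_0\big(\ell+t_{n+1}^{-1/2}+\mu_n\big).\tag{33}$$

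*Proof.* **Step 1: a corrector for $b$.** Define $z^j\in S_h$ by

$$\langle z^j,\psi\rangle_j+a_j(z^j,\psi)=a_j(b^j,\psi).$$

Proposition 4 with $\zeta=1$ gives $\|z^j\|_{1,\infty}\lesssim h$. By (31), $z^{j+1}-z^j$ solves the same problem with right-hand side $\mathcal O[0,\tau h\mu_j]$. Hence

$$\|z^{j+1}-z^j\|_\infty+\ell^{-1}\|z^{j+1}-z^j\|_{1,\infty}\lesssim\tau h\mu_j.$$

Put

$$\theta^j=\rho^j+z^j,\qquad\dot\theta^j=(\theta^{j+1}-\theta^j)/\tau,\qquad\tilde\beta_j=\eta_j^2+\ell\tau h\mu_j.$$

By (28) and (29),

$$\|\theta^j\|_{1,\infty}+\|\theta^{j+1}\|_{1,\infty}\lesssim\eta_j,\qquad\|\dot\theta^j-g^j\|_\infty\lesssim\eta_j\mu_j,\qquad\tau\|\dot\theta^j-g^j\|_{1,\infty}\lesssim\tilde\beta_j.\tag{34}$$

Equation (23) thus becomes a discrete heat equation:

$$\langle\dot\theta^j,\psi\rangle_j+a_j(\theta^{j+1},\psi)=\mathcal O[\eta_j\mu_j,\tilde\beta_j].\tag{35}$$

**Step 2: freezing the forms at level $n$.** Let $\mathcal A$ and $E$ refer to level $n$. Define $D_j$ by $\langle D_jz,\psi\rangle_n=\langle z,\psi\rangle_n-\langle z,\psi\rangle_j$, so that $D_n=0$. Since $M_j$ decreases in $j$, (31) gives the following bounds in the operator norm of $L^\infty$:

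$$\|D_j-D_{j+1}\|\lesssim\tau M_j,\qquad\|D_j\|\lesssim\sum_{l=j}^{n-1}\tau M_l\le\min\big(t_{n-j}M_j,\ Mt_{n-j}+2\ell^{-1}t_{n-j}^{1/2}\big).\tag{36}$$

The same sum bounds $a_n-a_j$ on $W^{1,\infty}\times W^{1,1}$.

By Hahn–Banach, a functional $\mathcal O[\alpha,\beta]$ is a sum $\mathcal O[\alpha,0]+\mathcal O[0,\beta]$. So (35) can be written as $(1+\tau\mathcal A)\theta^{j+1}=\theta^j+R^j$, where

$$R^j=\tau F^j+\tau G^j+D_j(\theta^{j+1}-\theta^j),$$

$$\|F^j\|_\infty\lesssim\eta_j\mu_j,\qquad\|G^j\|_{-1}\lesssim\tilde\beta_j+t_{n-j}M_j\eta_j.$$

**Step 3: Duhamel's formula.** We treat two families of operators $B_l$ together.

* For (a), let $B_l=E^l$, $\|\cdot\|=\|\cdot\|_{1,\infty}$, $\vartheta=\frac12$ and $\Sigma=\ell$.
* For (b), let $B_1=E/\tau$ and $B_l=(E^l-E^{l-1})/\tau$ for $l\ge2$. Let $\|\cdot\|=\|\cdot\|_\infty$, $\vartheta=1$, $\Sigma=\tau^{-1/2}$ and $i=0$.

With $S=\sum_{j=i}^nB_{n+1-j}R^j$, we have

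$$\theta^{n+1}=E^k\theta^i+S\quad\text{in (a)},\qquad\dot\theta^n=-E^{n+1}\mathcal A\theta^0+S\quad\text{in (b)}.$$

In both cases, Corollary 6 gives

$$\|B_lz\|+l\|(B_{l+1}-B_l)z\|\lesssim t_l^{-\vartheta}\|z\|_\infty,\qquad\|B_lz\|\lesssim t_l^{-\vartheta-1/2}\|z\|_{-1}\quad(l\ge2\text{ in the second}).$$

It also gives $\tau\sum_l\sup_z\|B_lz\|/\|z\|_{-1}\lesssim\Sigma$.

Summation by parts turns the contribution of the $D_j$ to $S$ into

$$-B_kD_i\theta^i+\sum_{j=i}^{n-1}\Big[(B_{n+1-j}-B_{n-j})D_j+B_{n-j}(D_j-D_{j+1})\Big]\theta^{j+1}.$$

By (34) and (36), the $j$th summand is $O(\tau t_{n+1-j}^{-\vartheta}M_j\eta_j)$. The term $t_{n-j}M_j\eta_j$ in the bound for $G^j$ contributes the same amount, and it vanishes for $j=n$. Therefore

$$\begin{aligned}\|S\|\lesssim{}&\sum_{j=i}^{n-1}\tau t_{n+1-j}^{-\vartheta}M_j\eta_j+\tau^{1-\vartheta}\mu_n\eta_n\\&+t_k^{-\vartheta}\big(Mt_k+\ell^{-1}t_k^{1/2}\big)\eta_i+\Sigma\max_{j\le n}\tilde\beta_j.\end{aligned}\tag{37}$$

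Whenever $\mu_j\le M_j$, we have $\tilde\beta_j\le K^2\eta_0^2+(M+1)h\sqrt\tau$.

**Step 4: proof of (a).** By Corollary 6, $\|E^k\theta^i\|_{1,\infty}\lesssim t_k^{-1/2}\|\rho^i\|_\infty+h$. By the smallness assumption, $\ell\max_j\tilde\beta_j\le\eta_0$.

Since $\sum_j\tau t_{n+1-j}^{-1/2}t_{j+1}^{-1/2}\lesssim1$, the terms of (37) that carry a factor $\ell^{-1}$ are $\lesssim\ell^{-1}K\eta_0\le\eta_0$. Finally, $\eta_{n+1}\lesssim\eta_0+\|\theta^{n+1}\|_{1,\infty}$. This proves (32).

**Step 5: proof of (b).** By Corollary 6, $\|E^{n+1}\mathcal A\theta^0\|_\infty\lesssim ht_{n+1}^{-1/2}$. Since $h^2\le\tau$, we have $\log(n+2)\lesssim\ell$, and so

$$\sum_{j<n}\tau t_{n+1-j}^{-1}M_j\lesssim M\ell+t_{n+1}^{-1/2}.$$

Also $\tau^{-1/2}\max_j\tilde\beta_j\le C_{K,M}\eta_0\mu_n$, because $\eta_0\lesssim\sqrt\tau$ and $\ell\sqrt\tau\le1$. Now (37) and (34) give (33). ∎

The next lemma gains a power of $h$ by duality with the exact heat kernel.

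**Lemma 13.** Under H($n$), $\max_{j\le n}\|\rho^j\|_\infty\le C_{K,M}(\tau+\ell h^2)$.

*Proof.* Here constants may depend on $K$ and $M$. They do not depend on two large numbers $L$ and $\Omega$ chosen below. We may assume $L\sigma^2\le1$.

Fix $m\le n$ and $y'\in\Gamma(t_m)$. Let $p_s$ be the heat kernel of $\Gamma(t_m)$ with pole $y'$. For $j\le m$, put

$$s_j=t_{m-j}+L\sigma^2,\qquad\varphi^j=p_{s_j}\circ\Phi_{t_m}\circ\Phi_{t_j}^{-1},\qquad\psi^j=I_h\varphi^j,\qquad Q_j=\langle\rho^j,\psi^j\rangle_j,$$

where $\psi^j$ is interpolated on mesh $j$.

We have $h+\|q^{j+1}-q^j\|_\infty\lesssim\sigma\le s_j^{1/2}$ and $\tau\le s_{j+1}$. So bounds of the form (10) persist when we take suprema over a simplex or over one time step. In particular,

$$\|\psi^j\|_1\lesssim1,\qquad\|\psi^j\|_{1,1}\lesssim s_j^{-1/2},\qquad\|\varphi^j-\psi^j\|_{1,1}\lesssim hs_j^{-1}.$$

The nodal values of $\psi^j$ are $p_{s_j}(\Phi_{t_m}(q_i^j))$. After pullback, the coefficients of the Laplacians at times $t_j$ and $t_m$ differ by $O(t_{m-j})$. Their difference applied to $p_{s_j}$ is therefore $O(1)$ in $L^1$. Taylor expansion and (30) give

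$$\|\psi^{j+1}-\psi^j+\tau I_h\Delta\varphi^j\|_1\lesssim\tau M_js_j^{-1/2}+\tau^2s_j^{-2}.$$

Replacing $\langle\rho^{j+1},I_h\Delta\varphi^j\rangle_j$ by $(\rho^{j+1},\Delta\varphi^j)_j$ costs $O(hs_j^{-3/2}\|\rho^{j+1}\|_\infty)$. With (29) and (31), we obtain

$$\frac{Q_{j+1}-Q_j}\tau=\langle g^j+f^j,\psi^j\rangle_j+a_j(\rho^{j+1},\varphi^j)+O\Big(\big(M_js_j^{-1/2}+\sigma s_j^{-3/2}\big)\|\rho^{j+1}\|_\infty\Big).$$

Drop the index $j$ for a moment. Since $\rho^+=r+\tau g-b+\tau f$, the first two terms on the right equal

$$\big[\langle g,\psi\rangle+a(r+\tau g,\psi)\big]+a(r+\tau g,\varphi-\psi)+(b,\Delta\varphi)+\langle f,\psi\rangle+\tau a(f,\varphi).$$

Estimate the bracket by (24), and the other terms by (28) and (29). Using $\eta_0\le\sigma$, we get

$$\begin{aligned}\frac{|Q_{j+1}-Q_j|}\tau\lesssim{}& h\eta_0s_j^{-1}+\tau M_j^2+\sigma s_j^{-3/2}\|\rho^{j+1}\|_\infty\\&+M_js_j^{-1/2}\big(\sigma^2+\|\rho^j\|_\infty+\|\rho^{j+1}\|_\infty\big).\end{aligned}\tag{38}$$

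We have $Q_0=0$. By (5), (10) and $\|\rho^m\|_{1,\infty}\lesssim\sigma$,

$$|Q_m-\rho^m(y')|\lesssim L^{-1/2}\|\rho^m\|_\infty+L^{1/2}\sigma^2.$$

The sums over $j<m$ satisfy

$$\sum\tau s_j^{-1}\lesssim\ell,\qquad\sum\tau\sigma s_j^{-3/2}\lesssim L^{-1/2},\qquad\sum\tau t_{j+1}^{-1/2}s_j^{-1/2}\lesssim1,$$

$$\sum\tau^2M_j^2\lesssim\tau+\ell^{-2}\tau\log(2+T/\tau)\lesssim\sigma^2.$$

Put $P=\max_{j\le n}e^{-\Omega t_j}\|\rho^j\|_\infty$. Sum (38), take the maximum over $y'$ and $m$, and use

$$\sum_{l\ge1}\tau t_l^{-1/2}e^{-\Omega t_l}\le2\Omega^{-1/2}.\tag{39}$$

The result is

$$P\lesssim L^{1/2}\sigma^2+\ell h\eta_0+\big(L^{-1/2}+\Omega^{-1/2}+\ell^{-1}+\sqrt\tau\big)P.$$

Fix $L$ and $\Omega$ large and absorb the last term. Since $\sigma^2+\ell h\eta_0\lesssim\tau+\ell h^2$, the lemma follows. ∎

## 6. Proofs of the theorems

We first record what H($n$) implies for $m\le n$. By (18) and (19), $\Gamma_h^m$ is embedded and $C$-shaped, and its normal has error $O(\eta_0)$. By Lemma 13, its parametrization over $\Gamma(t_m)$ satisfies $\|X-\mathrm{id}\|_\infty\le C(\tau+\ell h^2)$. This is (3).

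Moreover, $x_i^m=\Phi_{t_m}(q_i^m)+\rho_i^m\nu(y_i^m)$. Hence

$$\|X_h^m-\Phi_{t_m}\|\le C(\eta_0+\|q^m-q^0\|)\tag{40}$$

in both $L^\infty$ and $W^{1,\infty}$. It remains to propagate H($n$) and to bound $q^m-q^0$.

### Theorem 1 and Theorem 2(a)

Let $c_0=c(\Lambda_0)$ and $\Lambda=C(\Lambda_0)\ge\Lambda_0$ be the constants of Lemma 3. This fixes $C_1$. Choose

$$M=3,\qquad\Omega=(4C_1M)^2,\qquad K=2C_1(1+M\sqrt T)e^{\Omega T}.$$

From now on, $C$ may depend on these constants, and $c$ is chosen last. H(0) holds. Assume H($n$) and $t_{n+1}\le T$.

**The velocity for BGN.** Insert the second bound of (25) in (33). Since $\ell\eta_n^2/\tau\le C\varepsilon$, the resulting multiple of $\|g^n\|_\infty$ can be absorbed. Thus

$$\|g^n\|_\infty\le C\eta_0\big(\ell+t_{n+1}^{-1/2}\big)\le C\sqrt\varepsilon.\tag{41}$$

The first bound of (25) now gives

$$\|w^n\|_{1,\infty}\le C\Big(\frac{\eta_0^2}\tau+\ell\eta_0\Big)\big(\ell+t_{n+1}^{-1/2}\big)\le C\varepsilon\big(1+\ell^{-1}t_{n+1}^{-1/2}\big).\tag{42}$$

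Hence $\mu_n\le M_n$ if $\varepsilon$ is small.

**The velocity for Dziuk's scheme.** Put $\varepsilon'=\sqrt\tau+h/\sigma$. Use Lemma 9 together with $\ell_\sigma\le\sigma/h$, $\ell_\sigma\lesssim\ell$ and $\ell\sqrt\tau\le1$. This gives

$$\|g^n\|_\infty+\|w^n\|_{1,\infty}\lesssim K^2\varepsilon',\qquad\|w^n\|_\infty\lesssim K^2\eta_0.\tag{43}$$

Under the hypotheses of Theorem 2(a), $\varepsilon'$ is small. Hence $\mu_n\le M$.

**The distance.** For both schemes, (32) with $i=0$ now holds at every step up to $n$. Let $P=\max_{j\le n+1}e^{-\Omega t_j}\eta_j$. By (39) and the choice of $\Omega$,

$$P\le C_1(1+M\sqrt T)\eta_0+\tfrac12P.$$

Hence $\eta_{n+1}\le K\eta_0$.

**The mesh.** Sum (30) over the steps $0,\dots,n$. For BGN, (42) gives

$$\|q^{n+1}-q^0\|_{1,\infty}\le C\varepsilon.$$

For Dziuk's scheme, (43) gives

$$\|q^{n+1}-q^0\|_{1,\infty}\le Ct_{n+1}\varepsilon',\qquad\|q^{n+1}-q^0\|_\infty\le C\eta_0.\tag{44}$$

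In both cases the $W^{1,\infty}$ bound is at most $c_0$ if $c$ is small. By Lemma 3, $y^{n+1}$ is a $\Lambda$-mesh. This proves H($n+1$).

The bounds on $X_h^m$ follow from (40). The curvature bound follows from (27), (25) and (41). ∎

### Theorem 2(b)

If $\tau\ge h^{3/2}$, part (a) applies because $h$ is small. So let $\tau\le h^{3/2}$.

For the statement on $[0,T_0]$, take $\Lambda$ as above. For the statement involving $\Lambda'$, enlarge $\Lambda$ so that $\Lambda\ge2\Lambda'$. Put $K=3C_1$.

Estimate (43) needs no lower bound on $\tau$, and $\varepsilon'\le2$. We can therefore choose $M$, depending only on $K$, $\Lambda$ and the flow, so that H($n$) implies $\mu_n\le M$. Put $T_1=(3MK)^{-2}$.

Assume H($n$). If $t_{n+1}\le T_1$, use (32) with $i=0$, so that $\rho^i=0$. Otherwise choose $i$ with $T_1/2\le t_k\le T_1$, and bound $\rho^i$ by Lemma 13. In either case,

$$\eta_{n+1}\le C_1\Big(\eta_0+CT_1^{-1/2}(\tau+\ell h^2)+3MK\sqrt{T_1}\,\eta_0\Big)\le K\eta_0.$$

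The last inequality holds because $(\tau+\ell h^2)/\eta_0\le\sqrt h+\ell h$ is small.

It remains to check the mesh. Estimate (44) still holds.

* If $t_{n+1}\le T_0$ with $T_0$ small, then (44) and Lemma 3 show that $y^{n+1}$ is a $\Lambda$-mesh.
* Suppose instead that $\Gamma_h^{n+1}$ is $\Lambda'$-shaped. By Lemma 11, $y^{n+1}$ is a mesh of $\Gamma(t_{n+1})$. It is $2\Lambda'$-shaped because $\|x^{n+1}-y^{n+1}\|_{1,\infty}\lesssim\eta_{n+1}$ is small.

Thus H($n+1$) holds in both situations, and the conclusions follow as before.

Finally, fix $h$. The semidiscrete scheme is a smooth ordinary differential equation on the open set of nondegenerate polyhedra, and (1) is a consistent one-step method for it. As $\tau\to0$, the discrete solutions converge on every compact interval of existence, so the bounds pass to the limit.

On $[0,T_0]$, these bounds keep the solution in a compact set of nondegenerate polyhedra, so it exists on that whole interval. For the conditional statement, apply the fully discrete result with $2\Lambda'$ and let $\tau\to0$. ∎
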